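\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ham}{\mathrm{Ham}}

\begin{document}
\title{Braid types and actions of periodic orbits determine the metric entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every finite collection of periodic orbits of an area-preserving map of the sphere or the disk has a braid type, and every periodic orbit has an action. We show that these data determine the chaotic part of the dynamics. Two smooth maps with the same braid types and actions are measurably isomorphic on the sets where their Lyapunov exponents do not vanish. In particular, they have the same metric entropy. No hyperbolicity, genericity or topological conjugacy is assumed. As a consequence, two nondegenerate Hamiltonian diffeomorphisms of the sphere whose conjugacy classes are at Hofer distance zero have the same metric entropy.
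\end{abstract}

\section{Introduction and main results}

\paragraph{Preliminaries}
Let $\Sp=\C\cup\{\infty\}$ carry the round area form $\omega$ of total area $1$, and let $m$ be the corresponding measure. Diffeomorphisms are $C^\infty$, and Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=dH$. The Hofer norm of $\varphi\in\Ham(\Sp)$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all $H$ generating $\varphi$. It defines a bi-invariant metric $d_{Hofer}$, and hence a pseudometric on conjugacy classes,
\[
\delta(\varphi,\psi):=\inf_{g\in\Ham(\Sp)}d_{Hofer}(\varphi,g\psi g^{-1}).
\]

An isotopy $(\varphi_t)_{t\in[0,1]}$ starting at the identity is \textbf{pointed} if it fixes $\infty$. We write $\varphi$ both for the isotopy and for its time-one map. After conjugation by a rotation, every element of $\Ham(\Sp)$ comes from a pointed Hamiltonian isotopy. Compactly supported Hamiltonian isotopies of the disk are a special case, since the open disk of area $1$ is symplectomorphic to $\Sp\setminus\{\infty\}$.

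Let $\varphi$ be generated by $H$, with $H_t(\infty)=0$. A finite invariant set $Z\subset\C$ gives the \textbf{closed braid} $\{(t,\varphi_t(z)):z\in Z\}\subset S^1\times\C$. A periodic orbit $\gamma\subset\C$ of period $|\gamma|$ has \textbf{mean action}
\[
A_\varphi(\gamma):=\frac1{|\gamma|}\Big(\sum_{z\in\gamma}\int_0^1H_t(\varphi_t(z))\,dt+\int_D\omega\Big),
\]
where $D$ is a capping disk in $\C$ for the loop traced by $\gamma$.

We write $h(\mu)$ for the entropy of an invariant probability measure $\mu$. The \textbf{metric entropy} of $\varphi$ is $h(m)$. The \textbf{Pesin region} $\mathcal P(\varphi)$ is the set of points with a positive Lyapunov exponent. By Pesin's theorems \cite{Pe}, it is, up to a null set, a union of at most countably many ergodic components of positive area. We call these the \textbf{Pesin components}. On each of them the entropy of normalized area equals the Lyapunov exponent. Each splits into $k$ cyclically permuted pieces on which $\varphi^k$ is Bernoulli, and we call $k$ its period.

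\paragraph{Main results}
Braid types persist under Hofer-small perturbations. This was proved for fixed points by M. Alves and M. Meiwes \cite{AM}, for periodic orbits by M. Hutchings \cite{Hu}, and by G. Chen \cite{Ch} for the braids that F. Morabito \cite{Mo} attaches to maps preserving a link. A quantitative version is due to N. Grunder \cite{Gr}. The main dynamical application is that topological entropy is Hofer lower semicontinuous \cite{AM}. Topological entropy can also be computed from Floer barcodes \cite{CGG}.

Topological entropy, however, may be carried by a set of zero area. It is natural to ask whether braids, or the Hofer metric, see the chaos experienced by a positive proportion of orbits. Semicontinuity is of no use here. By J. Bochi's theorem \cite{Bo}, the metric entropy of any element of $\Ham(\Sp)$ can be made arbitrarily small by a $C^1$-small, hence Hofer-small, perturbation. We show that the answer is nevertheless positive.

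\begin{definition}\label{def:equiv}
Let $\varphi,\psi$ be pointed Hamiltonian isotopies. A \textbf{braid equivalence} is a bijection $\iota$ from the periodic points of $\varphi$ in $\C$ to those of $\psi$ with the following property. For each finite $\varphi$-invariant set $Z\subset\C$, the set $\iota Z$ is $\psi$-invariant, and the closed braids of $Z$ and $\iota Z$ are joined by an isotopy of closed braids that moves $(0,z)$ to $(0,\iota z)$ for all $z\in Z$. If in addition $A_\psi(\iota\gamma)=A_\varphi(\gamma)$ for all $\gamma$, we say that $\varphi$ and $\psi$ have the \textbf{same marked action spectrum}.
\end{definition}

Below, $Q_\varphi(\mu,\gamma)$ is the mean linking number of an invariant measure $\mu$ with a periodic orbit $\gamma$. It is defined in Section \ref{sec:link}.

\begin{thm}\label{thm1}
Let $\iota$ be a braid equivalence between pointed Hamiltonian isotopies $\varphi$ and $\psi$.
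\begin{enumerate}
\item For each ergodic measure $\mu$ of $\varphi$ with $h(\mu)>0$, there is a unique $\psi$-invariant probability measure $\mu'$ with $Q_\psi(\mu',\iota\gamma)=Q_\varphi(\mu,\gamma)$ for all periodic orbits $\gamma\subset\C$. The map $\mu\mapsto\mu'$ is a bijection between the ergodic measures of positive entropy, and $h(\mu')=h(\mu)$.
\item If $\iota$ also preserves mean actions, this bijection matches the Pesin components of $\varphi$ with those of $\psi$, preserving their areas, Lyapunov exponents and periods. Consequently there is an area-preserving measurable isomorphism $\mathcal P(\varphi)\to\mathcal P(\psi)$ conjugating $\varphi$ to $\psi$, and the two maps have the same metric entropy.
\end{enumerate}
\end{thm}

Theorem \ref{thm1} is in the spirit of the marked length spectrum rigidity of J.-P. Otal \cite{Ot} and C. Croke \cite{Cr}; see \cite{BDKL,BMR} for related work on billiards and magnetic flows. In those settings the systems are assumed to be hyperbolic or nonpositively curved, and the marking comes from that structure. In Theorem \ref{thm1}, the maps may have elliptic islands, homoclinic tangencies and degenerate orbits, and no continuity of $\iota$ is assumed.

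Call a map \textbf{nondegenerate} if all fixed points of all its positive iterates are nondegenerate. This condition is $C^\infty$-generic. It is compatible with positive metric entropy, as one sees by perturbing the examples of \cite{BT} outside their stochastic islands.

\begin{thm}\label{thm2}
Let $\varphi,\psi\in\Ham(\Sp)$ be nondegenerate, with $\delta(\varphi,\psi)=0$. Then, after conjugation by rotations, they come from pointed isotopies with the same marked action spectrum. In particular, their Pesin regions are isomorphic.
\end{thm}

\begin{corollary}
Let $\varphi,\psi\in\Ham(\Sp)$ be nondegenerate. Then $\delta(\varphi,\psi)>0$ if their metric entropies differ, if their Pesin regions have different areas, or if exactly one of them is Bernoulli.
\end{corollary}
\begin{proof}
The metric entropy is carried by the Pesin region, and the Pesin region of a Bernoulli map has full area. So all three statements follow from Theorem \ref{thm2}.
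\end{proof}

\begin{remark}
The isomorphism cannot be extended beyond the Pesin region. The Anosov--Katok method gives ergodic maps of $\Sp$ with only two periodic points \cite{FK}, and they have the same marked action spectrum as a rigid rotation. Our isomorphism comes from Ornstein's theorem, and we claim no regularity for it. We do not treat surfaces of positive genus.
\end{remark}

The proof of Theorem \ref{thm1} has three parts.

First, the linking numbers of \emph{every} invariant measure are approximated by those of convex combinations of periodic orbits (Proposition \ref{prop:periodic}). To prove this we inflate the area form along the measure, in the spirit of \cite{LM}, and differentiate the Weyl law for periodic Floer homology (PFH), following the idea of K. Irie \cite{Ir}. For the measure $m$ itself, statements of this kind are studied in \cite{BHS}; see also \cite{ACPS} on mean actions.

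Second, linking numbers determine the positive entropy part of a measure (Proposition \ref{prop:null}). The formula behind this is an analogue of Otal's description of symplectic area by lengths of closed geodesics \cite{Ot2}.

Third, braid types carry the entropy of each measure (Proposition \ref{prop:entropy}). Here we refine the idea, found in \cite{FH,AM}, of pinning a horseshoe by finitely many of its periodic orbits.

\section{Linking numbers and PFH spectral invariants}\label{sec:link}

We identify a periodic orbit with the uniform probability measure on it. A \textbf{periodic measure} is a finite convex combination of periodic orbits, among which $\{\infty\}$ is allowed.

\paragraph{The linking form}
Let $f$ be a pointed isotopy, not necessarily area-preserving. For distinct $x,y\in\C$, let $W_f(x,y)$ be the variation of $\frac1{2\pi}\arg(f_t(x)-f_t(y))$ over $t\in[0,1]$, as in \cite{GG}. A vector field on $\Sp$ vanishing at $\infty$ is Lipschitz on $\C$, with constant controlled by its $C^1$ norm on $\Sp$. Hence $W_f$ is bounded in terms of the $C^1$ norm of the generating vector field. We have $W_{fg}(x,y)=W_g(x,y)+W_f(gx,gy)$. In particular, a pointed conjugation changes $W_{f^N}$ by an amount bounded independently of $N$.

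For an arc $a\subset\C$ from $x$ to $x'$ and $y\in\C\setminus a$, let $\theta(a,y)$ be the variation of $\frac1{2\pi}\arg(\cdot-y)$ along $a$. Homotopy invariance gives
\begin{equation}\label{eq:arc}
W_f(x',y)-W_f(x,y)=\theta(f(a),f(y))-\theta(a,y).
\end{equation}

The function $W_f(\cdot,z)$ extends continuously when $z$ and $\infty$ are blown up to circles of directions. If $z$ is periodic, then $W_{f^N}(\cdot,z)=N\rho_f(z)+O(1)$ on the circle at $z$, where $\rho_f(z)$ is the rotation number of the derivative. The circle at $\infty$ defines $\rho_f(\infty)$ in the same way. We extend $W_f$ to $\Sp\times\Sp$ by
\[
W_f(\infty,\cdot)=W_f(\cdot,\infty)=\rho_f(\infty),\qquad W_f(z,z)=\rho_f(z)\ \text{ for periodic } z,
\]
and by zero on the rest of the diagonal. For finite signed invariant measures, put
\[
Q_f(\mu,\nu):=\iint W_f\,d\mu\,d\nu .
\]
This is a symmetric bilinear form, invariant under pointed conjugation, and $Q_{f^N}=NQ_f$ on $f$-invariant measures. We also set
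\[
|\sigma|_f:=\sup_\mu Q_f(\sigma,\mu)-\inf_\mu Q_f(\sigma,\mu),
\]
where $\mu$ runs over the invariant probability measures.

For a smooth invariant $2$-form $\sigma$ on $\Sp$, define on $\C$
\[
\alpha_\sigma(x)=\frac1{2\pi}\int d_x\arg(x-y)\,\sigma(y),\qquad L_\sigma(x)=\int W_f(x,y)\,\sigma(y).
\]
Then $d\alpha_\sigma=\sigma$, and integrating \eqref{eq:arc} gives $dL_\sigma=f^*\alpha_\sigma-\alpha_\sigma$. If $\int\sigma=0$, the logarithmic potential of $\sigma$ is smooth on $\Sp$. In that case $\alpha_\sigma$ and $L_\sigma$ extend smoothly, with $L_\sigma(\infty)=0$.

If $f$ is generated by $H$ with $H_t(\infty)=0$, then $\int_0^1(\alpha_\omega(X_{H_t})+H_t)\circ f_t\,dt$ has the same differential as $L_\omega$. The difference of these two functions tends to zero at $\infty$, so they agree. This gives the well-known identity
\begin{equation}\label{eq:action}
A_f(\gamma)=Q_f(m,\gamma).
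\end{equation}

\begin{definition}
Let $Z\ni\infty$ be a finite $f$-invariant set. Pointed isotopies $f_n$ converge to $f$ \textbf{tamely along $Z$} if the following hold.
\begin{enumerate}
\item They converge uniformly, and the functions $W_{f_n}$ are uniformly bounded.
\item On $Z$ we have $f_n=f$ and $\rho_{f_n}=\rho_f$.
\item There is a constant $C$ with the following property. For each $N$, each $z\in Z$ has a neighborhood whose other points, for large $n$, wind $N\rho_f(z)$ times around $z$ under $f_n^N$, up to an error $C$. For $z=\infty$, the winding is measured by the argument in $\C$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:cont}
Suppose that $f_n\to f$ tamely along $Z$. Let $\mu_n\to\mu$ and $\nu_n\to\nu$ be weakly convergent sequences of $f_n$-invariant probability measures. Assume either that $\nu$ has no atoms, or that $\nu_n=\nu$ is supported on $Z$. Then $Q_{f_n}(\mu_n,\nu_n)\to Q_f(\mu,\nu)$. In particular, $Q_f(\cdot,\gamma)$ is weakly continuous on invariant probability measures for every periodic orbit $\gamma$.
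\end{lemma}
\begin{proof}
By Skorokhod's theorem, we can realize $\mu_n\times\nu_n$ by random pairs $(x_n,y_n)$ converging almost surely to $(x,y)$. In the second case we take $y_n=y$. Fix $N$. If $x,y\in\C$ are distinct, then $W_{f_n^N}(x_n,y_n)\to W_{f^N}(x,y)$. Almost surely, the only other possibilities are $x=\infty\ne y$ and, in the second case, $x=y\in Z$ or $y=\infty$. For these, tameness gives
\[
\limsup_n|W_{f_n^N}(x_n,y_n)-W_{f^N}(x,y)|\le C+1 .
\]
The integrands are uniformly bounded, so $\limsup_n|Q_{f_n}(\mu_n,\nu_n)-Q_f(\mu,\nu)|\le(C+1)/N$. Now let $N\to\infty$. The last statement is the case $f_n=f$.
\end{proof}

\paragraph{The Weyl law}
We use the PFH spectral invariants $c_d(H)$, $d\ge1$, of Hamiltonians on $\Sp$. We need only the following properties; see \cite[Section 3]{CHS} for the first three, and \cite[Theorem 1.5]{CPZ}, \cite[Theorem 8.1]{EH} for the last.
\begin{itemize}
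\item $d\int_0^1\min(H_t-G_t)\,dt\le c_d(H)-c_d(G)\le d\int_0^1\max(H_t-G_t)\,dt$.
\item For $H$ of mean zero, $c_d(H)$ depends only on the conjugacy class of its flow in the universal cover of $\Ham(\Sp)$.
\item $c_d(H)$ is a sum of actions of capped periodic orbits with total period $d$.
\item $e_d(H):=\frac1d(c_d(H)-c_d(0))-\int_0^1\!\int H_t\,\omega\,dt$ tends to zero as $d\to\infty$.
\end{itemize}
Since $\pi_1(\Ham(\Sp))=\mathbb Z/2$, the function $e_d$ takes at most two values on the Hamiltonians generating a given map $\varphi$, one for each lift. Let $E_d(\varphi)$ be the larger absolute value. Each $E_d$ is $1$-Lipschitz for $\delta$. It therefore extends to the Hausdorff completion $\mathcal X$ of $(\Ham(\Sp),\delta)$, and $E_d\to0$ pointwise on $\mathcal X$.

\begin{lemma}\label{lem:weyl}
Let $(\varphi^s)_{s\in[0,1]}$ be a smooth path in $\Ham(\Sp)$ generated by $K_s$. Suppose that, for every $s$, the average of $K_s$ over each orbit of $\varphi^s$ of period at most $d$ is at most $b$. Then
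\[
\int_0^1\!\!\int K_s\,\omega\,ds\le b+E_d(\varphi^0)+E_d(\varphi^1).
\]
\end{lemma}
\begin{proof}
After a $C^\infty$-small perturbation of the path, the fixed points of the first $d$ iterates of $\varphi^s$ are nondegenerate for all but finitely many $s$ \cite{Me}. By compactness, this increases $b$ arbitrarily little. Let $H^s$ generate a fixed isotopy to $\varphi^0$ followed by the path up to time $s$.

Near a nondegenerate parameter, the sums of actions with total period $d$ form a locally finite family of smooth functions of $s$. The derivative of such a function is the sum of $K_s$ over the $d$ points involved, so it is at most $db$. The Lipschitz function $c_d(H^s)$ takes its values on these graphs. Thus its derivative is at most $db$ almost everywhere, and $c_d(H^1)-c_d(H^0)\le db$. The lemma follows from the definition of $e_d$.
\end{proof}

If $f$ preserves an area form $\omega_0$ of total area $1$, Moser's theorem identifies $(\Sp,\omega_0)$ with $(\Sp,\omega)$. We obtain a well-defined point $[f,\omega_0]\in\mathcal X$.

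\begin{lemma}\label{lem:moser}
Let $f$ be a pointed isotopy whose time-one map preserves two area forms $\omega_0,\omega_1$ of total area $1$. Put $\sigma=\omega_1-\omega_0$. Then
\begin{align}
\delta([f,\omega_0],[f,\omega_1])&\le|\sigma|_f,\label{eq:A}\\
Q_f\Big(\sigma,\frac{\omega_0+\omega_1}2\Big)&\le\sup_{|\gamma|\le d}Q_f(\sigma,\gamma)+E_d([f,\omega_0])+E_d([f,\omega_1]).\label{eq:B}
\end{align}
\end{lemma}
\begin{proof}
Let $\omega_s=\omega_0+s\sigma$. Let $g_s$ be the flow of the vector field $V_s$ given by $\omega_s(V_s,\cdot)=-\alpha_\sigma$, so that $g_s^*\omega_s=\omega_0$. The path $g_s^{-1}fg_s$ joins the two classes. Its velocity is $g_s^*(f_*V_s-V_s)$, and
\[
\omega_s(f_*V_s-V_s,\cdot)=\alpha_\sigma-f_*\alpha_\sigma=d(L_\sigma\circ f^{-1}).
\]
So the path is generated by $K_s=L_\sigma\circ f^{-1}\circ g_s$. The mean of $K_s$ is $Q_f(\sigma,\omega_s)$, and its average over the orbit $g_s^{-1}\gamma$ is $Q_f(\sigma,\gamma)$. Lemma \ref{lem:weyl} gives \eqref{eq:B}.

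Adding $du$ to $\alpha_\sigma$ replaces $L_\sigma$ by $L_\sigma+u\circ f-u$. We may therefore replace it by $\frac1N\sum_{j<N}L_\sigma\circ f^j$. The oscillation of this function tends to $|\sigma|_f$ as $N\to\infty$, which proves \eqref{eq:A}.
\end{proof}

\paragraph{Inflation}
Next we replace area forms by periodic measures. Geometrically, the periodic points become disks that fill almost all of the sphere, so that the map preserves a link as in \cite{Ch,Mo}.

\begin{lemma}\label{lem:inflate}
To each pointed Hamiltonian isotopy $f$ and each periodic measure $P$ of $f$ one can assign $[f,P]\in\mathcal X$ with the following properties.
\begin{enumerate}
\item $[f,P]$ does not change when $f$ is deformed through area-preserving maps that agree on a neighborhood of the support of $P$.
\item Inequalities \eqref{eq:A} and \eqref{eq:B} hold with periodic measures $P_0,P_1$ in place of $\omega_0,\omega_1$.
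\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: making $f$ rigid near a finite invariant set $Z$.} Choose Darboux charts centered at the points of each orbit in $Z$. If the linearized return map is conjugate to a rotation, choose them so that each $Df(z)$ is a rotation, and put $R_z=Df(z)$. Otherwise the return map has a real eigenline. Then choose the charts so that each $Df(z)$ preserves the horizontal axis, and let $R_z=\pm I$ be such that $Df(z)^{-1}R_z$ is triangular with positive diagonal. We make these choices once for each germ of a map along an orbit.

The germ $f^{-1}\circ Df(z)$ is generated by a Hamiltonian vanishing to third order at $z$. Cutting it off at a small radius $r$ gives a $C^1$-small isotopy $\tau_r$, with $f\tau_r$ linear on a disk of radius comparable to $r$. The map $Df(z)^{-1}R_z$ is generated by a quadratic Hamiltonian that vanishes on the horizontal axis. Cutting it off at radius $r^2$ gives an isotopy $\kappa_r$ that preserves both half-axes, and whose vector field is $C^1$-bounded uniformly in $r$. Do this at all points of $Z$, and put $f^{(r)}=f\tau_r\kappa_r$. This map equals $R_z$ near $z$, and its rotation numbers on $Z$ are those of $f$.

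We claim that $f^{(r)}\to f$ tamely along $Z\cup\{\infty\}$. Only the third condition needs proof, and only at orbits where $\kappa_r$ is nontrivial. Fix $N$ and take $r$ small. If $x$ is near $z$ but at distance at least $r^{3/2}$ from it, the first $N$ iterates of $x$ miss the support of $\kappa_r$, and $C^1$-closeness applies. If the distance is smaller, these iterates stay in the region where the map preserves the horizontal axis. By \eqref{eq:arc}, the winding of $x$ then differs from that of a half-axis by an amount bounded independently of $N$. This proves the claim.

\emph{Step 2: definition of $[f,P]$.} Let $Z$ be the support of $P$. Replace each atom of $P$ by a rotationally symmetric bump of the same mass, inside the disk where $f^{(r)}=R_z$. Using the same profile along each orbit, we get an invariant smooth form $\beta_P\ge0$. Radial segments of these disks are mapped to radial segments, and these subtend uniformly bounded angles. By \eqref{eq:arc}, moving $y$ to the center of its disk changes $W_{(f^{(r)})^N}(x,y)$ by an amount bounded independently of $N$. Hence
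\begin{equation}\label{eq:bump}
Q_{f^{(r)}}(\beta_P,\cdot)=Q_{f^{(r)}}(P,\cdot).
\end{equation}
By \eqref{eq:A} and \eqref{eq:bump}, the limit
\[
[f,P]:=\lim_{\epsilon\to0}\,[f^{(r)},\epsilon\omega+(1-\epsilon)\beta_P]
\]
exists and does not depend on the bumps.

Consider a path of $\omega$-preserving maps that agree with $f^{(r)}$ near $Z$. Its Hamiltonian $K_s$ is locally constant near $Z$. If the bumps are small, the same path is generated by $\epsilon K_s$ with respect to $\epsilon\omega+(1-\epsilon)\beta_P$. So the limit is constant along the path. It follows that $[f,P]$ is independent of $r$, is unchanged when $Z$ is enlarged, and has the first property.

For the second property, take $Z$ to contain both supports and apply Lemma \ref{lem:moser} to $f^{(r)}$. Let $\epsilon\to0$, using \eqref{eq:bump}. Then let $r\to0$, using Lemma \ref{lem:cont} and the fact that limits of orbits of period at most $d$ have period at most $d$.
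\end{proof}

\begin{proposition}\label{prop:periodic}
Let $\varphi$ be a pointed Hamiltonian isotopy and $\mu$ an invariant probability measure. For any periodic orbits $\gamma_1,\dots,\gamma_k$ and any $\epsilon>0$, there is a periodic measure $P$ with $|Q_\varphi(\mu-P,\gamma_i)|<\epsilon$ for all $i$.
\end{proposition}
\begin{proof}
Note that $Q_\varphi(\cdot,\{\infty\})$ is constant on probability measures. By separation of convex sets in $\mathbb R^k$, it therefore suffices to prove
\begin{equation}\label{eq:L}
Q_\varphi(\sigma,\mu)\le\sup_\gamma Q_\varphi(\sigma,\gamma)
\end{equation}
when $\sigma=\nu_+-\nu_-$ is a difference of periodic measures. We may assume that $\mu$ is ergodic and has no atoms. Let $Z$ consist of $\infty$ and the supports of $\nu_\pm$.

Choose two recurrent $\mu$-generic points $x,x'$ on different orbits. Let $n$ run through a sequence with $\varphi^n(x)\to x$, and put $\Gamma_n=\{x,\dots,\varphi^{n-1}(x)\}$. We close up this orbit segment as follows. In a Darboux chart at $x$, join $\varphi^n(x)$ to $x$ by two straight segments whose lengths tend to zero with $1/n$. For a generic choice of the middle vertex, the two lines containing them meet the forward orbits of $x$ and $x'$ only at $\varphi^n(x)$ and $x$, respectively.

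Fix a Hamiltonian flow supported in $[-1,2]\times[-1,1]$ that carries a neighborhood of $(0,0)$ to $(1,0)$ by translations. Transplant it affinely to a thin rectangle around each of the two segments. If the rectangles are thin enough, composing $\varphi$ with these two pushes gives a Hamiltonian map $f_n$ with periodic orbit $\Gamma_n$. An affine change of coordinates alters winding numbers by at most $1$. So $W_{f_n}$ is bounded independently of $n$ and of the thinness, and $f_n\to\varphi$ tamely along $Z$. Construct $f'_{n'}$ and $\Gamma'_{n'}$ from $x'$ in the same way. Both $\Gamma_n$ and $\Gamma'_{n'}$ converge to $\mu$.

Fix $t\in(0,1)$ and put
\[
P_n^\pm=(1-t)\Gamma_n+t\nu_\pm,\qquad P'^{\pm}_{n'}=(1-t)\Gamma'_{n'}+t\nu_\pm .
\]
Given large $n,n'$, make the rectangles thinner still and perform all four pushes. The resulting map $\chi$ has both $\Gamma_n$ and $\Gamma'_{n'}$ as periodic orbits. It is obtained from $f_n$ by a deformation that is constant near $\Gamma_n\cup Z$, and from $f'_{n'}$ by one that is constant near $\Gamma'_{n'}\cup Z$. Lemma \ref{lem:inflate} gives
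\[
\delta([f_n,P_n^\pm],[f'_{n'},P'^{\pm}_{n'}])=\delta([\chi,P_n^\pm],[\chi,P'^{\pm}_{n'}])\le|\Gamma_n-\Gamma'_{n'}|_\chi .
\]
By Lemma \ref{lem:cont}, the right side tends to zero as $n,n'\to\infty$. Hence $[f_n,P_n^\pm]$ converges to some $\xi_\pm\in\mathcal X$.

Now apply \eqref{eq:B} to $f_n$ and $P_n^\pm$, and let $n\to\infty$ with $d$ fixed. Orbits of $f_n$ of period at most $d$ accumulate only on periodic orbits of $\varphi$. By Lemma \ref{lem:cont},
\[
t\,Q_\varphi\Big(\sigma,(1-t)\mu+t\frac{\nu_++\nu_-}2\Big)\le t\sup_\gamma Q_\varphi(\sigma,\gamma)+E_d(\xi_+)+E_d(\xi_-).
\]
Let $d\to\infty$, divide by $t$, and let $t\to0$. This proves \eqref{eq:L}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We first show that linking numbers detect measures of positive entropy.

\begin{definition}
A finite signed $\varphi$-invariant measure $\sigma$ is \textbf{null} if there is a constant $c$ such that
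\[
\sum_{\gamma\subset\C}|\gamma|\,|Q_\varphi(\sigma,\gamma)-c|<\infty,
\]
where the sum runs over periodic orbits.
\end{definition}

\begin{lemma}\label{lem:quad}
Let $p\in\C$ be a hyperbolic periodic point. Let $D\subset\C$ be a quadrilateral whose sides lie alternately in one branch of $W^s(p)\setminus\{p\}$ and in $W^u(p)\setminus\{p\}$, and meet transversally at the corners. If $\sigma$ is null, then $\sigma(D)=0$.
\end{lemma}
\begin{proof}
No point of $\partial D$ is recurrent in both time directions, so $|\sigma|(\partial D)=0$. Let $F=\varphi^k$ fix $p$ with positive eigenvalues. By Hartman's theorem \cite{Ha}, $F$ is linear in some $C^1$ coordinate box around $p$. Label the corners $x_1,\dots,x_4$ counterclockwise, so that $[x_1,x_2]$ and $[x_3,x_4]$ are stable. Choose $j$ so that $F^j$ takes the stable sides into the stable axis of the open box, and $F^{-j}$ takes the unstable sides into its unstable axis.

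Each $x_i$ is a transverse homoclinic point. So for large $n$ there are points $x_i^n\to x_i$ of $F$-period $2n$ whose iterates from time $j$ to time $2n-j$ lie in the box. Let $\gamma_i^n$ be their $\varphi$-orbits. Note that $2n\le|\gamma_i^n|\le2nk$.

Join $x_i^n$ to $x_{i+1}^n$ by an arc $a_i$. For odd $i$ we require $F^j(a_i)$ to be a straight segment in the box, and for even $i$ we require this of $F^{-j}(a_i)$. Bending each segment very slightly at a generic middle vertex, we arrange that the open arcs have zero $|\sigma|$-measure. The loops $\partial_n=a_1a_2a_3a_4$ converge to $\partial D$. Since $F^n(x_i^n)=F^{-n}(x_i^n)$, the arcs
\[
F^n(a_1),\quad F^{-n}(a_2),\quad F^n(a_3),\quad F^{-n}(a_4)
\]
also form a loop $c_n$. By linearity, $c_n$ is a polygon in the box with eight sides, and it shrinks to $p$. It lies strictly on one side of the unstable axis, because both stable sides of $D$ belong to the same branch.

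Put $\Theta(a)=\int_{\C\setminus a}\theta(a,y)\,d\sigma(y)$. The winding numbers of $\partial_n$ and $c_n$ are uniformly bounded, since these loops consist of boundedly many images of segments under fixed $C^1$ embeddings. By dominated convergence,
\[
\Theta(\partial_n)\to\sigma(D),\qquad\Theta(c_n)\to0 .
\]
Apply \eqref{eq:arc} for $F^n$ to the arcs $a_1$, $a_3$, $F^{-n}(a_2)$ and $F^{-n}(a_4)$, and integrate against the invariant measure $\sigma$. This gives
\[
\Theta(c_n)-\Theta(\partial_n)=\sum_{i=1}^4(-1)^i\int W_{F^{2n}}(x_i^n,y)\,d\sigma(y)+o(1)=2nk\sum_{i=1}^4(-1)^iQ_\varphi(\sigma,\gamma_i^n)+o(1).
\]
The error comes from possible atoms at the endpoints of the arcs. It is $O(\sum_in|\sigma|(\{x_i^n\}))=O(\sum_i|\sigma|(\gamma_i^n))$, which tends to zero because the periods tend to infinity. Finally, the constant $c$ cancels in the alternating sum, so the right side tends to zero when $\sigma$ is null.
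\end{proof}

\begin{proposition}\label{prop:null}
If the difference of two invariant probability measures is null, then their ergodic decompositions agree on the set of ergodic measures of positive entropy.
\end{proposition}
\begin{proof}
Write the difference as $\sigma=\sigma_+-\sigma_-$, with $\sigma_\pm$ nonnegative, invariant and mutually singular. We must show that both have zero entropy. Suppose that $\sigma_+$ does not. By Ruelle's inequality, there is a small compact subset $K\subset\C$ of a Pesin block such that $\sigma_+(K)>0$, $\sigma_-(K)=0$, and $\sigma_+$ has no atoms in $K$. Choose an open set $U\supset K$ with $\sigma_-(U)<\sigma_+(K)/2$.

We use standard facts from \cite{Ka} and \cite[Supplement]{KH}. In a chart around $K$, the local stable and unstable manifolds of points of $K$ are almost vertical and almost horizontal graphs that vary continuously. By Katok's closing lemma, almost every $x\in K$ is a limit of hyperbolic periodic points whose local manifolds are graphs of the same kind and converge to those of $x$.

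Each local stable manifold meets $K$ in a set of zero $\sigma_+$-measure. Indeed, by recurrence, one of positive measure lies in the stable manifold of a periodic point, and its mass is then concentrated at that point. The stable graphs through any full measure subset of $K$ are linearly ordered, so only countably many of them are isolated on one side. The same holds for unstable graphs. Hence almost every $x\in K$ lies in arbitrarily small quadrilaterals bounded by local manifolds of periodic points. Taking finitely many of these manifolds, we obtain a grid whose closed cells contained in $U$ cover, by their interiors, more than half of $K$ in $\sigma_+$-measure.

Let $p$ be one further periodic point of the same kind. The local stable and unstable manifolds of all these points cross each other transversally. Apply the inclination lemma to an iterate that fixes all the points and all their branches. One branch of $W^s(p)$ accumulates in $C^1$ on some stable line of the grid. It therefore crosses the local unstable manifolds of all the grid's periodic points, and so accumulates on every stable line. Likewise, $W^u(p)$ accumulates on every unstable line.

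After moving the lines slightly, Lemma \ref{lem:quad} thus applies to every cell. Summing over the cells contained in $U$ gives $0\ge\sigma_+(K)/2-\sigma_-(U)>0$, a contradiction.
\end{proof}

From now on, $\iota$ is a braid equivalence between $\varphi$ and $\psi$. We set $\iota(\infty)=\infty$.

\begin{proposition}\label{prop:entropy}
Let $\mu$ be an ergodic measure of $\varphi$ with $h(\mu)>0$. There is a $\psi$-invariant probability measure $\nu$ with $h(\nu)\ge h(\mu)$ and $Q_\psi(\nu,\iota\gamma)=Q_\varphi(\mu,\gamma)$ for all periodic orbits $\gamma\subset\C$.
\end{proposition}
\begin{proof}
Entropy is upper semicontinuous on the invariant measures of a $C^\infty$ map \cite{Ne}, and $Q_\psi(\cdot,\iota\gamma)$ is continuous. By compactness, it suffices to fix $\epsilon>0$ and a finite invariant set $Z_1\ni\infty$, and to find $\nu$ with
\begin{equation}\label{eq:goal}
h(\nu)\ge h(\mu)-2\epsilon,\qquad|Q_\psi(\nu,\iota\gamma)-Q_\varphi(\mu,\gamma)|\le2\epsilon\quad\text{for }\gamma\subset Z_1\cap\C .
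\end{equation}

\emph{Step 1: a horseshoe.} Katok's construction \cite[Theorem S.5.9 and its proof]{KH} provides a rectangle $R$ disjoint from $Z_1$, an arbitrarily large $N$, and $M\ge e^{N(h(\mu)-\epsilon)}$ disjoint vertical strips $V_j\subset R$. The map $F=\varphi^N$ takes these strips hyperbolically onto disjoint horizontal strips $H_j\subset R$. Moreover, all $\varphi$-invariant probability measures on the orbit of this horseshoe are as close to $\mu$ as we wish. By Lemma \ref{lem:cont}, we may assume that their linking numbers with each $\gamma\subset Z_1$ are within $\epsilon$ of $Q_\varphi(\mu,\gamma)$.

The symbols are ordered horizontally by the $V_j$ and vertically by the $H_j$. At most four symbols are extreme for one of these orders. Any other symbol lies between some two extreme ones in both orders, since otherwise all the extreme symbols would lie on one side of it in one of the orders. So, after reflecting $R$ if necessary, there are symbols $-,+$ and a set $\mathcal A$ of at least $(M-4)/6\ge e^{N(h(\mu)-2\epsilon)}$ symbols such that
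\[
V_-<V_j<V_+,\qquad H_-<H_j<H_+\qquad(j\in\mathcal A).
\]
Let $R_0$ be the open rectangle enclosed by $V_\pm$ and $H_\pm$. Let $\Lambda\subset R_0$ be the horseshoe of $F$ on the alphabet $\mathcal A$.

\emph{Step 2: pinning the horseshoe.} Let $Z$ be the union of $Z_1$ and the $F$-orbits of period three with itineraries $(e,j,e')$, where $e,e'\in\{-,+\}$ and $j\in\mathcal A$. All the new points lie in $V_\pm$ or $H_\pm$, so $Z\cap R_0=\emptyset$. For $j\in\mathcal A$, the strip $V_j\cap F^{-1}(V_\pm)$ contains exactly two points of $Z$, one in $H_-$ and one in $H_+$. Join them within that strip by an arc $b_j^\pm$ that crosses $R_0$ once, along a local stable manifold.

Let $S$ be the compact surface obtained by blowing up $Z$. Let $\tilde S$ be its universal cover and $\tilde F$ a lift of $F$. A \emph{line} is a properly embedded compact arc in $\tilde S$; every line separates $\tilde S$. A line is \emph{between} two others if it is disjoint from them and separates them. For a lift $\tilde R$ of $R_0$, the lifts of the arcs $b_j^\pm$ that cross $\tilde R$ are its \emph{vertical lines}. We call the two with index $j$ its \emph{$j$-th pair}. We claim the following.

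\begin{quote}
$(*)$ Let $\tilde x\in\tilde R$ lie over $x\in\Lambda\cap V_j$, and let $\tilde R'$ be the lift of $R_0$ containing $\tilde F(\tilde x)$. Then $\tilde F^{-1}$ takes each vertical line of $\tilde R'$ to a line between the $j$-th pair of $\tilde R$.
\end{quote}

Indeed, the arcs $F(b_j^\pm)$ lie in $V_\pm$, so they are disjoint from all the $b_i^\pm$. The local unstable manifold of $x$ contains an arc through $x$ from $b_j^-$ to $b_j^+$. Its image runs from $V_-$ to $V_+$ along the local unstable manifold of $F(x)$. The lift of this image crosses each vertical line of $\tilde R'$ exactly once, which proves $(*)$.

Fix a lift $\tilde R$ and a local unstable manifold of $\Lambda$. For each word $w\in\mathcal A^n$, choose $x_w\in\Lambda$ on this manifold with itinerary starting with $w$, and lift it to $\tilde x_w\in\tilde R$. Fix one of the arcs $b_j^\pm$ and call it $b$. Let $\tilde b_w$ be its lift crossing the copy of $R_0$ that contains $\tilde F^n(\tilde x_w)$.

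By $(*)$ and induction, for $0\le i<n$ the line $\tilde F^{i-n}(\tilde b_w)$ is between the $w_i$-th pair of the copy of $R_0$ containing $\tilde F^i(\tilde x_w)$. If $w$ and $w'$ first differ in position $i$, these copies coincide for $w$ and $w'$, but the pairs differ. No line is between two different pairs of one copy. Hence the lines $\tilde b_w$ are pairwise distinct.

Extend the part of the chosen unstable manifold in $R_0$, within $V_-$ and $V_+$, to an embedded arc with endpoints in $Z$ and interior disjoint from $Z$. Let $\ell$ be its lift through $\tilde R$. The two boundary components of $\tilde S$ on which $\ell$ ends lie on opposite sides of each vertical line of $\tilde R$. They therefore lie on opposite sides of each $\tilde F^{-n}(\tilde b_w)$.

\emph{Step 3: passing to $\psi$.} Let $\hat Z$ be the union of the $\varphi$-orbits meeting $Z$. By Definition \ref{def:equiv} and isotopy extension, there is an orientation-preserving diffeomorphism $g$, equal to $\iota$ on $\hat Z$, with the following property. The isotopy $g^{-1}\psi g$ can be deformed to $\varphi$ through pointed isotopies whose time-one maps agree with $\varphi$ on $\hat Z$.

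Put $G=g^{-1}\psi^Ng$. The deformation determines a lift $\tilde G$ that permutes the boundary components of $\tilde S$ exactly as $\tilde F$ does. By Step 2, the line $\tilde G^n(\ell)$ meets every $\tilde b_w$. Choose $\tilde y_w\in\ell$ with $\tilde G^n(\tilde y_w)\in\tilde b_w$, and let $y_w\in S$ be its projection.

Fix a metric on $S$ and a small $\eta>0$, independent of $n$. If the orbits of $y_w$ and $y_{w'}$ stay $\eta$-close up to time $n$, then so do the orbits of their lifts, by uniform continuity. Distinct lifts of $b$ are a definite distance apart, so this forces $w=w'$. Thus the $y_w$ form an $(n+1,\eta)$-separated set. By \cite[Lemma 4.5.2]{KH}, some limit $\bar\nu$ of the measures
\[
\frac1{n|\mathcal A|^n}\sum_w\sum_{i<n}\delta_{G^i(y_w)}
\]
is $G$-invariant and has entropy at least $\log|\mathcal A|$. The boundary circles carry no entropy. Project $\bar\nu$ to $\Sp$, push it forward by $g$, and average over $\psi^0,\dots,\psi^{N-1}$. We obtain a $\psi$-invariant measure $\nu$ with $h(\nu)\ge h(\mu)-2\epsilon$.

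It remains to compare linking numbers. For $z\in Z_1\cap\C$, choose a continuous branch $a_z$ of $\frac1{2\pi}\arg(\cdot-z)$ on $\tilde S$. The integer
\[
W_F(x,z)-a_{F(z)}(\tilde F(\tilde x))+a_z(\tilde x)
\]
does not depend on $\tilde x$, and it is unchanged by the deformation from $F$ to $G$. The points $\tilde x_w,\tilde y_w$ are a bounded distance apart, and so are $\tilde F^n(\tilde x_w),\tilde G^n(\tilde y_w)$. Therefore $W_{G^n}(y_w,z)-W_{F^n}(x_w,z)$ is bounded independently of $n$ and $w$.

Average over $z\in\gamma$ and over $w$, and divide by $nN$. The term with $F$ is eventually within $2\epsilon$ of $Q_\varphi(\mu,\gamma)$, by Step 1. The term with $G$ converges to $Q_\psi(\nu,\iota\gamma)$ along our subsequence. This is because $W_G(\cdot,z)$ is continuous on $S$, and invariant measures on the boundary circles give exactly the rotation numbers used to define $Q$. This proves \eqref{eq:goal}.
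\end{proof}

Say that invariant probability measures $\mu$ of $\varphi$ and $\nu$ of $\psi$ \textbf{match} if, for some constant $c$,
\[
\sum_{\gamma\subset\C}|\gamma|\,|Q_\psi(\nu,\iota\gamma)-Q_\varphi(\mu,\gamma)-c|<\infty .
\]
This relation is symmetric and respects convex combinations. Two measures that match the same measure have null difference.

\begin{lemma}\label{lem:match}
Every $\varphi$-invariant probability measure $\mu$ matches some $\nu$ with $h(\nu)\ge h(\mu)$.
\end{lemma}
\begin{proof}
We may treat separately the zero entropy part and the positive entropy part of the ergodic decomposition of $\mu$.

Suppose that $h(\mu)=0$. Proposition \ref{prop:periodic} gives a net of periodic measures $P_i$ with $Q_\varphi(P_i,\gamma)\to Q_\varphi(\mu,\gamma)$ for every $\gamma$. Pass to a subnet on which $\iota_*P_i$ converges to some $\nu$ and the mass of each orbit $\gamma$ converges to some $w_\gamma$. Then $\sum w_\gamma\le1$. For orbits $\gamma,\gamma'\subset\C$, the sum of $W_\varphi(x,y)$ over distinct points $x\in\gamma$, $y\in\gamma'$ is an invariant of the closed braid. So $\iota$ can alter only the terms of $Q$ that involve rotation numbers. By Lemma \ref{lem:cont},
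\[
Q_\psi(\nu,\iota\gamma)-Q_\varphi(\mu,\gamma)=\frac{w_\gamma}{|\gamma|}\big(\rho_\psi(\iota\gamma)-\rho_\varphi(\gamma)\big)+w_{\{\infty\}}\big(\rho_\psi(\infty)-\rho_\varphi(\infty)\big).
\]
Rotation numbers are bounded, so $\nu$ matches $\mu$.

Now suppose that almost all ergodic components of $\mu$ have positive entropy. Consider the pairs $(\lambda,t)$ for which some $\psi$-invariant probability measure $\nu$ satisfies $0\le t\le h(\nu)$ and $Q_\psi(\nu,\iota\gamma)=Q_\varphi(\lambda,\gamma)$ for all $\gamma\subset\C$. They form a compact convex set. By Proposition \ref{prop:entropy}, it contains $(\lambda,h(\lambda))$ for almost every ergodic component $\lambda$ of $\mu$. Hence it contains the barycenter $(\mu,h(\mu))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\mu$ be ergodic with $h(\mu)>0$. By Proposition \ref{prop:null}, an invariant probability measure whose difference with $\mu$ is null must equal $\mu$.

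Let $\mu'$ be given by Proposition \ref{prop:entropy}. Suppose that $\mu'=s\nu_1+(1-s)\nu_2$, where $0<s<1$ and the $\nu_i$ are invariant probability measures. Lemma \ref{lem:match}, applied to $\iota^{-1}$, gives $\mu_i$ matching $\nu_i$ with $h(\mu_i)\ge h(\nu_i)$. Then $s\mu_1+(1-s)\mu_2$ matches $\mu'$, so it equals $\mu$. Ergodicity gives $\mu_1=\mu_2=\mu$. Thus $h(\nu_i)\le h(\mu)\le h(\mu')$. Since entropy is affine, all these entropies are equal.

This holds for every decomposition, so $\mu'$ has no zero entropy part, and neither do $\nu_1$ and $\nu_2$. Both match $\mu$, so $\nu_1=\nu_2$ by Proposition \ref{prop:null}. Hence $\mu'$ is ergodic and $h(\mu')=h(\mu)$. By the first paragraph, applied to $\psi$, it is the only measure matching $\mu$. Exchanging $\varphi$ and $\psi$ gives the inverse map. This proves the first statement.

Assume now that $\iota$ preserves mean actions. By \eqref{eq:action}, the area measure of $\varphi$ matches the area measure of $\psi$. Let $\mu$ be normalized area on a Pesin component of area $a$, and write $m=a\mu+(1-a)\lambda$. By Lemma \ref{lem:match}, some $\lambda'$ matches $\lambda$. Then
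\[
a\mu'+(1-a)\lambda'-m
\]
is null for $\psi$. By Proposition \ref{prop:null}, $\mu'$ has weight at least $a$ in the ergodic decomposition of $m$ under $\psi$. So $\mu'$ is normalized area on a Pesin component of $\psi$ of area at least $a$. By symmetry, this area is exactly $a$, and every Pesin component of $\psi$ arises in this way. The Lyapunov exponents agree because the entropies do.

To compare periods, note that $\iota$ is also a braid equivalence between $\varphi^k$ and $\psi^k$. Let $\mu_1,\dots,\mu_r$ be the $\varphi^k$-ergodic components of $\mu$. The first statement gives distinct $\psi^k$-ergodic measures $\mu_1',\dots,\mu_r'$. If $\gamma$ is a $\varphi^k$-orbit contained in the $\varphi$-orbit $\hat\gamma$, then $Q_{\varphi^k}(\mu,\gamma)=kQ_\varphi(\mu,\hat\gamma)$, and similarly for $\mu'$. So $\mu'$ and $\frac1r\sum\mu_i'$ have the same linking numbers with all $\psi^k$-orbits in $\C$. By Proposition \ref{prop:null}, they are equal. Hence $\mu$ and $\mu'$ have the same number of ergodic components under every iterate, and therefore the same period.

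Bernoulli shifts of equal entropy are isomorphic \cite{Or}. It follows that corresponding Pesin components are isomorphic. Together, these isomorphisms give the required map $\mathcal P(\varphi)\to\mathcal P(\psi)$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We use Hutchings's theorem \cite[Theorem 1.7]{Hu}, which for the sphere says the following. Let $\alpha$ be a finite set of nondegenerate simple periodic orbits of $\varphi$. Let $\varphi'$ be nondegenerate and obtained from $\varphi$ by a Hamiltonian perturbation of sufficiently small oscillation $\epsilon$. Then $\varphi'$ has a set of simple periodic orbits whose braid in the mapping torus is isotopic to that of $\alpha$.

We also need the fact that, along this isotopy, the action of each orbit changes by $O(d\epsilon)$, where $d$ is the total period of $\alpha$. This is not part of the statement in \cite{Hu}, but it follows from the construction of the isotopy there (see \cite[Remark 1.11]{Hu}). The trivial cylinders over $\alpha$ are deformed until they break into holomorphic cylinders in two cobordisms, one from $\varphi$ to $\varphi'$ and one back. These cylinders give the isotopy. Their union is homologous to the trivial cylinders, so their energies add up to $O(d\epsilon)$. Each energy is nonnegative and equals the corresponding difference of actions up to $O(d\epsilon)$. Hence each such difference is $O(d\epsilon)$.

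\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\psi_n=g_n\psi g_n^{-1}$ converge to $\varphi$ in the Hofer metric. After a rotation, choose a pointed Hamiltonian isotopy to $\varphi$, and extend it to $\psi_n$ by a short path. By nondegeneracy, the set $\alpha_N$ of all orbits of $\varphi$ of period at most $N$ is finite. For large $n$, Hutchings's theorem gives a braid isotopy in $S^1\times\Sp$ from $\alpha_N$ to a set of orbits of $\psi_n$. The hypothesis is symmetric in $\varphi$ and $\psi$, so the two maps have equally many orbits of each period. We therefore obtain a bijection $\iota_{N,n}$ between the points of period at most $N$ of $\varphi$ and of $\psi$. There are finitely many such bijections for each $N$. A diagonal argument produces a bijection $\iota$ between all periodic points, whose restriction to each finite set agrees with $\iota_{N,n}$ along a sequence for which the changes of action tend to zero.

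Conjugate $\psi$ by a rotation so that $\iota(\infty)=\infty$. Composing each braid isotopy with a family of loops of rotations, we may keep the strand at $\infty$ constant. This does not affect actions measured relative to that strand. After conjugating back to $\psi$, we get pointed Hamiltonian isotopies to $\psi$ for which the closed braids in $S^1\times\C$ correspond under $\iota$, and for which the mean actions converge to those of $\varphi$.

Up to homotopy, two pointed isotopies to $\psi$ differ by a number of full turns, and a full turn shifts all mean actions by $1$. Since there is a fixed point other than $\infty$, the homotopy class of our isotopies is eventually constant. For this class, $\iota$ is a braid equivalence and preserves mean actions exactly. Theorem \ref{thm1} now applies.
\end{proof}

\end{document}
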